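\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\wt}{\widetilde}
\newcommand{\bL}{\overline\Lambda}

\title{A Finiteness Theorem for Boundary Slopes of Taut Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A taut foliation of a one-cusped hyperbolic 3-manifold which meets the boundary torus in a suspension determines a slope. We prove that the set of all such slopes is a finite union of closed intervals with rational endpoints, as the L-space conjecture predicts. All but finitely many rational slopes in this set are realized by taut foliations which extend over the Dehn filling.
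\end{abstract}

\section{Introduction}

Let $M$ be a compact oriented 3-manifold whose boundary is a torus $T$ and whose interior has a complete hyperbolic metric of finite volume. A {\it slope} is a line through the origin in $H_1(T;\mathbb R)$, so the slopes form a circle. Our foliations are co-oriented and transverse to $T$, and they have smooth leaves and continuous tangent planes. A foliation is {\it taut} if every leaf meets a closed transversal.

A foliation $\F$ {\it detects} the slope $r$ if $\F$ is taut, $\F|_T$ has no Reeb annulus, and the leaves of $\F|_T$ have asymptotic direction $r$. It {\it strongly detects} $r$ if in addition $\F|_T$ is a foliation by circles. In that case $\F$ extends to a taut foliation of the Dehn filling $M(r)$. We write $D(M)$ for the set of detected slopes. Background on slope detection is in \cite{BC,BGH}.

Calegari suggested in 2002 that the set of fillings of a given manifold which have taut foliations can be quite complicated \cite[remarks after Question 2.1]{Cal}. The L-space conjecture suggests otherwise. Its relative form \cite{BGH}, together with the description of L-space fillings by J.~and S.~Rasmussen \cite{RR}, predicts that $D(M)$ is the whole circle or a closed interval with rational endpoints. For graph manifolds this structure was found by Boyer and Clay \cite{BC}. For hyperbolic manifolds there are local results, near the longitude \cite{LR} and near irrational slopes \cite{Lyu}. The strongest general results are those of Massoni and Zung \cite{MZ}, who describe the slopes of the foliations transverse to one fixed flow. This gives no control as the flow varies, and to our knowledge it has been open whether $D(M)$ is closed, or has finitely many components.

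Call a flow $\Phi$ on $M$ {\it admissible} if it is smooth, nonsingular, volume preserving and tangent to $T$, and its orbits in $T$ are the fibers of a circle fibration. Let $Z(\Phi)\subset D(M)$ be the set of slopes of foliations transverse to $\Phi$.

\begin{thm}\label{Compact}
At least one of the following holds.
\begin{enumerate}
\item[(a)] Every slope is detected, and every rational slope, with at most one exception, is strongly detected.
\item[(b)] If distinct slopes $r_i\in D(M)$ converge to $r$, then there is an admissible flow $\Phi$ such that $Z(\Phi)$ contains $r$ and infinitely many $r_i$.
\end{enumerate}
\end{thm}

\begin{thm}\label{Slopes}
The set $D(M)$ is a finite union of closed intervals, possibly degenerate, with rational endpoints. All but finitely many rational slopes in $D(M)$ are strongly detected.
\end{thm}

We do not prove that $D(M)$ is connected, or that its endpoints are the ones given by Floer homology.

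Our argument puts a foliation into normal form by an infinite isotopy. This method is due to Brittenham \cite{Br} and Gabai \cite{GaK}, who treat closed manifolds. Gabai showed that what disappears in the limit is a taut sutured manifold, and Agol and Li \cite{AL} combined these results with efficient triangulations. Here the boundary slope must also survive. This needs care, since even a fiber may fail to have a spun normal form \cite{Wal}. We therefore prove the normal form result we need. The co-orientation makes a direct proof possible.

Theorem \ref{Slopes} is deduced from Theorem \ref{Compact} in Section \ref{Flows}. Sections \ref{Systems} and \ref{Filling} introduce normal systems and turn them into foliations. Sections \ref{Moves} and \ref{Cusp} go in the opposite direction, and Section \ref{Limits} proves Theorem \ref{Compact}.

\section{Flows and Proof of Theorem 1.2}\label{Flows}

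We use the theorems of Massoni and Zung \cite{MZ} on box-convexity, irrational slopes and Dehn filling. For one boundary torus and an admissible flow $\Phi$ they say the following.
\begin{enumerate}
\item[(Z1)] $Z(\Phi)$ is an interval in the complement of the slope of $\Phi|_T$.
\item[(Z2)] Every irrational point of $Z(\Phi)$ is an interior point.
\item[(Z3)] Every rational interior point of $Z(\Phi)$ is strongly detected.
\end{enumerate}

\begin{lemma}\label{FlowLemma}
A foliation which detects a slope is transverse to an admissible flow.
\end{lemma}

\begin{proof}
This is the usual construction \cite{Su}. Choose a fibration $\theta:T\to S^1$ with fibers transverse to $\F|_T$. On a thin collar $T\times[0,\epsilon]$ take the closed form $f(t)\,d\theta\wedge dt$, where $f$ is a bump function with $f(0)\ne0$ and the sign makes the form nonnegative on $\F$. Add closed 2-forms dual to finitely many closed transversals in the interior, until the sum is positive on $\F$ everywhere. The vector field dual to the sum under a volume form is admissible.
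\end{proof}

\begin{proof}[Proof of Theorem \ref{Slopes}]
In case (a) of Theorem \ref{Compact} there is nothing to prove. In case (b) the set $D(M)$ is closed. Let $r\in D(M)$. By Lemma \ref{FlowLemma}, $r$ lies in some $Z(\Phi)$. If $D(M)$ accumulates at $r$ from one side, then by (b) and (Z1) some $Z(\Phi)$ contains a neighborhood of $r$ on that side. Hence a neighborhood of $r$ in $D(M)$ is covered by at most two sets $Z(\Phi)$. By compactness,
$$D(M)=Z(\Phi_1)\cup\dots\cup Z(\Phi_k).$$
A closed finite union of intervals is a finite union of closed intervals. Its frontier is rational by (Z2). By (Z3), a rational point of $D(M)$ is strongly detected unless it is an endpoint of some $Z(\Phi_j)$.
\end{proof}

\section{Normal Systems}\label{Systems}

We first recall some standard facts \cite{CC}. Suppose $\F$ detects a slope. The leaves of its lift to the universal cover $\wt M$ are simply connected and properly embedded, and the lift has no closed transversal. Every leaf of $\F$ can be reached from every point by a descending transversal. There is no torus leaf, since every torus in $M$ separates. Conversely, a foliation with no torus leaf and no Reeb annulus in $T$ is taut.

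A torus in $M$ is parallel to $T$, bounds a solid torus, or bounds a region contained in a ball. We call collars of $T$, solid tori, and submanifolds contained in balls {\it elementary regions}. We use blow-ups of leaves and smoothing of foliations without comment, see \cite{KR}.

Decompose the interior of $M$ into convex ideal polyhedra \cite{EP} and truncate them. We obtain a decomposition of $M$ into {\it cells}. The edges and faces lying in $T$ are {\it boundary} edges and faces, and the others are {\it inner}. Fix a component $P$ of $\partial\wt M$. It is a Euclidean plane tiled by convex polygons, with stabilizer $\Z^2$.

A {\it normal disc} is a properly embedded disc in a cell whose boundary crosses at least one edge, and crosses no edge of the cell twice. Two normal discs are {\it parallel} if they are isotopic through normal discs. There are finitely many parallel classes. A disc which misses $T$ and cuts off a single boundary face is {\it peripheral}.

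A {\it normal system} $\Lambda$ is a nonempty countable family of disjoint co-oriented normal discs which fit together across the inner faces. Only the combinatorial pattern matters, including the order of the intersection points on each edge. The discs assemble into surfaces, the {\it leaves} of $\Lambda$. The {\it depth} of $\Lambda$ is the supremum of the radii of round discs in $P$ over which some lifted leaf has a connected sheet of peripheral discs.

We call $\Lambda$ {\it closed} if it misses $T$. We say that $\Lambda$ {\it has slope $r$} if two conditions hold. First, each boundary edge is crossed with only one co-orientation. Second, $\wt\Lambda\cap P$ is a nonempty family of oriented lines, and there is a unit vector $u$ in the direction $r$ such that each line can be parametrized to stay within distance $c$ of a path $t\mapsto p+tu$. The constant $c$ depends only on $M$ and is fixed in Section \ref{Moves}. Under these conditions the lines are linearly ordered by their co-orientation.

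A {\it stack} is a set of consecutive parallel discs with the same co-orientation.

\begin{defn}\label{Realizable}
A normal system which is closed or has a slope is {\it realizable} if its discs are partitioned into finitely many stacks, and the following hold.
\begin{enumerate}
\item[(1)] The leaves of $\wt\Lambda$ are simply connected.
\item[(2)] Every finite set of discs lies, with its co-orientations, in the leaves of a foliation of $M\cup(\text{collar})$ which detects a slope. The closed region between any two of these discs in the same stack is foliated by parallel normal discs.
\end{enumerate}
\end{defn}

The foliation in (2) may depend on the finite set. By (2), a lifted leaf of $\Lambda$ meets each lifted stack at most once, since otherwise we would find a closed transversal in $\wt M$. So lifted leaves are properly embedded and separate $\wt M$. In particular, a lifted leaf contains at most one of the coherently co-oriented lines in $P$.

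Give a normal disc $E$ the dihedral angle at each corner on an inner edge, and the angle $\pi/2$ at each corner on a boundary edge. Its combinatorial area, in the sense of Casson and Lackenby \cite{La}, is
$$a(E)=\sum_{\text{corners}}(\pi-\text{angle})-2\pi.$$
By Rivin's inequalities for convex ideal polyhedra \cite{Ri}, a disc missing $T$ has $a(E)\ge0$, with equality only if it is peripheral. Let $a_0$ be the least positive area of a normal disc.

\begin{lemma}\label{Area}
Let $Q$ be a compact surface assembled from discs of a normal system of depth at most $\rho$. If $\partial Q$ consists of $p$ arcs and $-\chi(Q)\le p$, then $Q$ has at most $Cp$ discs, where $C=C(M,\rho)$.
\end{lemma}

\begin{proof}
By Gauss--Bonnet, the total area is at most $-2\pi\chi(Q)+\pi p\le3\pi p$. At most $p$ discs meet $T$, and each has area greater than $-2\pi$. Hence at most $p+5\pi p/a_0$ discs are not peripheral. By the bound on depth, every disc is a bounded number of steps from one of these or from $\partial Q$. Each disc has boundedly many neighbors.
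\end{proof}

Taking $p=0$, we see that a system of finite depth has no sphere or torus leaf.

\begin{lemma}\label{Elementary}
No leaf of a realizable system of finite depth lies in an elementary region.
\end{lemma}

\begin{proof}
Suppose that one does, and let $\ell$ be a lift of it. The fundamental group of the region has abelian image in $\pi_1(M)$, and $\ell$ has boundedly many discs in each lifted cell. So combinatorial balls in $\ell$ grow at most quadratically, uniformly in the center.

The leaf $\ell$ contains arbitrarily large balls missing $\partial\ell$. This is clear if $\partial\ell=\emptyset$. Otherwise the region is a collar, and $\ell$ is a half-plane bounded by an undistorted line. Consider the outer frontier of a very large ball centered at $o\in\partial\ell$. If $\ell$ stayed within bounded distance of $\partial\ell$, the nearest point projection of this frontier would move by bounded steps from one side of $o$ to the other. The frontier would then pass near $o$, which is absurd.

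Let $B_k$ be concentric balls missing $\partial\ell$. They are planar, so Lemma \ref{Area} gives $|B_k|\le C'(|B_{k+1}|-|B_k|)$. This forces exponential growth, a contradiction.
\end{proof}

\section{From Normal System to Foliation}\label{Filling}

In this section $\Lambda$ is realizable and has finite depth. We complete it to a lamination $\bL$ as follows. Replace each leaf by parallel copies indexed by $\mathbb Q$. This preserves realizability, as we can blow up the foliations in (2). Take the order completion on each edge. Finally open a gap at each end of a stack, and at each of the countably many cuts obtained by continuing these across faces. The leaves of the thickened system are dense in $\bL$. They accumulate on every boundary leaf, from the side opposite its gap. The depth is unchanged, and Lemma \ref{Area} applies to $\bL$.

A {\it piece} is the closure of a component of a cell minus $\bL$. A piece which is the product region between two parallel discs is a {\it slab}. It is {\it coherent} or {\it opposed} according as the two co-orientations agree or not. The remaining pieces are {\it irregular}. As in Kneser's lemma, the number of irregular pieces and the number of their faces are bounded in terms of $M$. There are finitely many opposed slabs, since each separates two stacks, and they miss $T$.

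Any collection of slabs, glued along their common faces, is an $I$-bundle over a surface. Call a component $Q$ of this surface {\it small} if it is compact, misses $T$, and has at least $-\chi(Q)$ boundary circles. Otherwise call it {\it large}. Thus a large coherent component is noncompact, or meets $T$, or has genus at least two.

A {\it core} is a finite union $K$ of pieces which contains all irregular pieces and opposed slabs, and such that the remaining slabs form only large components. Any finite union of pieces containing the irregular and opposed ones becomes a core when we add the small components formed by the remaining slabs. Starting with just the irregular and opposed pieces, we obtain the core $K_0$.

Glue the pieces of a core along their common faces, and shrink slightly at the edges to obtain a submanifold $G\subset M$. This is a sutured manifold \cite{GaI}. The surfaces $R_\pm$ are the parts of $\partial G$ in $\bL$. The annular sutures are made of faces of slabs outside the core and of strips in $T$. If $\Lambda$ is closed, then $T$ is a toral suture.

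We will use Thurston's inequality \cite{Th}, see \cite{GaV} for our degree of smoothness. Let $\F$ be taut, and let $S$ be an embedded oriented surface with no sphere or disc components, each of whose boundary curves is transverse to $\F$ or lies in a leaf. Then the relative Euler number satisfies
$$|e(\F,S)|\le-\chi(S).$$

\begin{lemma}\label{Taut}
Let $G$ come from a core. Let $S\subset G$ be an embedded oriented surface without spheres which is homologous to $R_+$ and is bounded by the central curves of the annular sutures. Then $\chi(S)\le\chi(R_\pm)$. The sutured manifold $G$ is taut, and each of its components meets both $R_+$ and $R_-$.
\end{lemma}

\begin{proof}
By Lemma \ref{Elementary}, a sphere in $G$ bounds a ball containing no leaf. So $G$ is irreducible.

Suppose an annular suture is null-homotopic in $M$, and let $s$ be its boundary curve in $R_+$. Nearby leaves of $\Lambda$ close up when they follow $s$, because a lifted leaf meets a stack at most once. The resulting curves bound discs in their leaves. These discs have bounded size by Lemma \ref{Area}, so $s$ also bounds a disc in its leaf. If this disc contained a side of a slab outside the core, it would contain a side of the whole component of that slab, which would then be small. So the disc is a component of $R_+$. The same holds for $R_-$. By Lemma \ref{Elementary}, this component of $G$ is a product ball, where the inequality is obvious.

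Discard the product balls. Now all sutures are essential in $M$, so $S$ has no disc components. Take a thin collar $R_+\times[0,\epsilon]$ on the side away from $G$. Over each disc of $R_+$, the discs of $\Lambda$ in this collar belong to a single stack and accumulate on $R_+$. Choose finitely many of them so that the regions between them cover a subcollar $R_+\times[\epsilon',\epsilon'']$. For each curve of $\partial R_+$, include also the discs of a strip in a leaf which runs once around that curve within the subcollar.

Let $\F$ be the foliation given by Definition \ref{Realizable}(2). We may take it transverse to the fibers of the subcollar. Each strip either closes up or returns at a different height. In the second case we tilt it to get a closed transversal. Hence there is a section $R'$ of the subcollar whose boundary curves are transverse to $\F$ or lie in leaves. Projection along the fibers identifies $T\F|_{R'}$ with $TR'$, so $e(\F,R')=\chi(R_+)$.

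Extend $S$ by vertical annuli to $\partial R'$. The resulting surface and $R'$ have the same framed boundary and are homologous in $M$. Thurston's inequality gives $\chi(S)\le\chi(R_+)$. The argument for $R_-$ is the same.

By Lemma \ref{Area}, the surfaces $R_\pm$ have no sphere or torus components. The inequality therefore shows that they are incompressible and norm minimizing. If a component of $G$ missed $R_-$, its part of $R_+$ would be closed and null-homologous. Deleting that part would increase $\chi$, which is impossible. The same applies with the signs exchanged.
\end{proof}

Call a foliation of $G$ {\it good} if it is tangent to $R_\pm$, is transverse to the sutures without Reeb annuli, and each leaf meets a closed transversal or a transversal from $R_-$ to $R_+$. Good foliations exist by Lemma \ref{Taut} and Gabai's theorem \cite[Theorem 4.2]{GaI}.

\begin{lemma}\label{Extend}
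Let $K$ be a core. A foliation of $K$ which is tangent to $R_\pm$ and transverse to the interval fibers of the annular sutures extends to a foliation $\F$ of $M$ which contains $\bL$ and is a product on each slab outside $K$. If the foliation of $K$ is good, then $\F$ is taut. If in addition $\Lambda$ has slope $r$, then $\F$ detects $r$.
\end{lemma}

\begin{proof}
We must foliate $Q\times I$ transversely to the fibers for each large component $Q$, with the foliation prescribed over the part of $\partial Q$ adjacent to $K$. If $Q$ is noncompact or meets $T$, the prescribed boundary loops form part of a free basis of $\pi_1(Q)$, and there is no obstruction. Otherwise $Q$ has positive genus, and we use the fact that every increasing homeomorphism of an interval is a commutator.

Suppose the foliation of $K$ is good. If $\Lambda$ has slope $r$, its boundary lines are coherently oriented and the strips between them are foliated transversely to their fibers. So $\F|_T$ has slope $r$ and no Reeb annulus.

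It remains to exclude a torus leaf. There is none in $\bL$, by Lemma \ref{Area}. A leaf meeting a slab outside $K$ contains a cover of a large component, so it is not a torus. A torus leaf inside $G$ bounds an elementary region, which lies in $G$ and misses $R_\pm$ by Lemma \ref{Elementary}. Such a leaf meets neither kind of transversal in the definition of a good foliation.
\end{proof}

\begin{lemma}\label{Bound}
If $\Lambda$ has a slope and has depth at most $\rho$, then it is realizable with at most $N(M,\rho)$ stacks.
\end{lemma}

\begin{proof}
Let $Q$ be a component formed by opposed slabs, with $b$ boundary circles. Its horizontal boundary lies in $R_+$, say. Replace that part of $R_+$ by the $b$ vertical annuli. This changes $\chi$ by $-2\chi(Q)$ and creates at most $b$ spheres, which we discard. Lemma \ref{Taut} gives $-2\chi(Q)-2b\le0$, so $Q$ is small.

Thus $K_0$ consists of the irregular pieces and of small components whose frontiers lie on those pieces. Lemma \ref{Area}, applied to their horizontal boundaries, bounds the number of pieces of $K_0$. Take as new stacks the maximal families of discs in a cell which are not separated by a piece of $K_0$. A taut foliation given by Lemma \ref{Extend} satisfies Definition \ref{Realizable}(2) for these stacks.
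\end{proof}

\begin{lemma}\label{Closed}
If there is a closed realizable system of finite depth, then Theorem \ref{Compact}(a) holds.
\end{lemma}

\begin{proof}
Consider the component of $G$ containing $T$. A torus in it which cobounds a submanifold of $G$ with $T$ is parallel to $T$. Indeed, otherwise $\Lambda$ would lie in the elementary region on its other side.

This is the hypothesis under which Gabai constructs a sutured manifold hierarchy disjoint from $T$, see \cite[Theorem 1.8, Step 1]{GaII}, applied to the double of $G$ along $R_\pm$. The hierarchy ends in the union of a product sutured manifold and a taut sutured collar $H=T\times I$. The inner torus of $H$ has parallel annular sutures, of some slope $\delta$. The construction of \cite[Theorem 4.2]{GaI} extends a good foliation of the last manifold to a good foliation of $G$, with no change near $T$.

Fiber $H$ by circles of slope $\delta$. For $s\ne\delta$, take the linear foliation of slope $s$, which is transverse to these circles. Spin it along the annuli of $R_\pm$ on the inner torus. This gives a good foliation of $H$ which is linear of slope $s$ on $T$.

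For $s=\delta$, decompose $H$ once more, along a vertical annulus from $T$ to a suture. The result is a solid torus with longitudinal sutures, which is taut. We obtain a good foliation of $H$ with a closed boundary leaf of slope $\delta$. In both cases Lemma \ref{Extend} finishes the proof.
\end{proof}

\section{Normalizing Moves}\label{Moves}

Let $\F$ detect a slope $r$ which is not parallel to a boundary edge. Blow up a countable dense set of leaves, and keep the name $\F$. The complement of the inserted open products is a nowhere dense lamination $\lambda$. Let $\mathcal L$ be the countable set of boundary leaves of $\wt\lambda$.

A circle homeomorphism is conjugate to maps arbitrarily close to a rotation. So we may isotope $\F$ until $\F|_T$ is nearly linear. Its lifted leaves then cross the boundary edges transversely and meet each boundary face in at most one arc. The iterates of a lifted circle homeomorphism stay within distance one of those of the corresponding translation. Since we may use one of two fixed curves as a cross section, the second condition for having slope $r$ holds with a constant $c$ depending only on $M$. From now on we do not move $\F$ near $T$.

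By general position, the faces are transverse to $\lambda$. Each inner edge is a finite union of arcs transverse to $\F$, whose endpoints are outside $\lambda$. We call these arcs, and the boundary edges, {\it blocks}. We use the two usual normalizing isotopies \cite{Br,GaK}.

\medskip\noindent{\it The disc move.} Let $\Sigma$ be a sphere just inside the boundary of a cell. Null-homotopic curves in leaves have trivial holonomy, so $\lambda\cap\Sigma$ consists of circles. These bound discs in leaves, which by Reeb stability and compactness fall into finitely many parallel families. A circle innermost on $\Sigma$ bounds a disc in $\Sigma$ and a disc in a leaf, and together these bound a ball. Push the family across this ball. After finitely many steps $\lambda$ misses $\Sigma$. When this has been done for each cell, $\lambda$ meets every cell in discs and every face in arcs.

\medskip\noindent{\it The edge move.} Suppose a disc of $\lambda$ in a cell meets an edge in consecutive points $x,y$. Their co-orientations are opposite, so the edge is inner. The segment $[x,y]$ and an arc in the disc bound a bigon in the cell. Push everything meeting this bigon across the edge, and then apply disc moves.

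\medskip
In either move, the support of the isotopy meets the edges only near finitely many segments. The ends of each segment are oppositely co-oriented points of one leaf, and all points of $\lambda$ in the segment are deleted. Two consequences will be important. An arc of $\lambda$ in a face is unchanged unless one of its endpoints is deleted. Also, {\it the surviving part of a block is an interval, along which the foliation has not moved}, since no deleted segment lies within a single block.

Begin with disc moves. List the pairs of points in which leaves of $\mathcal L$ meet an edge, modulo $\pi_1(M)$, so that each pair occurs infinitely often. At step $n$, perform the edge move for the $n$th pair if it is possible. Let $\lambda_n\subset\F_n$ be the result.

A leaf $\ell\in\mathcal L$ meets a lifted cell's edges in finitely many points. So its discs in that cell have the same boundaries for all large $n$. These stable discs are normal, because every pair is considered infinitely often. They form a normal system $\Lambda$ of slope $r$. We call $\ell$ the {\it label} of its stable discs. Several leaves of $\wt\Lambda$ may have the same label.

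\begin{lemma}\label{Normalize}
The system $\Lambda$ is realizable.
\end{lemma}

\begin{proof}
Put two discs in the same stack if they are parallel and their corresponding corners lie in the same blocks. There are finitely many stacks.

Consider a simple closed curve made of arcs of $\wt\Lambda$ with label $\ell$. From some step on it is fixed, and it bounds a disc in the current position of $\ell$. The finite set of points in which this disc meets the edges can only decrease. So the disc stabilizes, which proves (1).

A finite set of discs of $\Lambda$ is present in $\lambda_n$ for large $n$. Consider the region between two of them in the same stack. Its vertical edges lie in surviving parts of blocks, so they are transverse to $\F_n$. It follows that all discs of $\lambda_n$ in the region are parallel. By compactness, all but finitely many of the gaps between them are already foliated as products.

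The vertical faces of the remaining gaps are product rectangles in the complementary $I$-bundles of $\lambda_n$. They have disjoint interiors, and their sides are transverse to the product foliation. By the standard straightening of discs in $I$-bundles \cite{Wa}, we can isotope the foliation within these bundles to be transverse to all the rectangles. The gaps are then products by Reeb stability. This proves (2).
\end{proof}

\section{Trimming at the Cusp}\label{Cusp}

The system just constructed may wind around the cusp many times, or even infinitely often. We remove this winding by moving the boundary torus inward.

Let $Y_0$ be the ordered set of lines of $\wt\Lambda\cap P$. A vertex $v$ of $P$ determines a cut $y(v)$ in $Y_0$. Let $e_v$ be the inner edge starting at $v$. Suppose that $g\in\Z^2$ has the following property. Over each face of $P$ there is a run of consecutive peripheral discs, indexed in the order of their co-orientation by an interval of $Y_0$. This interval contains the cuts $gy(v)$ for all vertices $v$ of the face. The indexing is equivariant and is preserved by gluing across faces.

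There is then a torus parallel to $T$ which lies within these runs and meets $e_v$ at the level $gy(v)$. The system cuts it in a copy of the original boundary pattern. Discard the collar outside this torus and identify what remains with $M$. We call this operation {\it trimming}.

The result is a normal system of slope $r$, and it is realizable. Indeed, its lifted leaves are obtained by cutting simply connected leaves along lines. Its stacks come from finitely many subdivisions of the old ones. The old foliations still satisfy Definition \ref{Realizable}(2), with a longer collar.

\begin{lemma}\label{Untwist}
There is a constant $\rho_0=\rho_0(M)$ with the following property. If a realizable system has finite depth and has the boundary pattern of Section \ref{Moves}, then finitely many trimmings reduce its depth to at most $\rho_0$.
\end{lemma}

\begin{proof}
Take $\rho_0$ large compared with $c$, the diameters of the boundary faces, and the lengths of a basis of $\Z^2$. Suppose there is a peripheral sheet over a disc $\Omega\subset P$ of radius $\rho_0$. The region between the sheet and $P$ is a union of prisms. A normal disc in such a prism misses the top, and meets the bottom in at most one arc. So it is peripheral, or it covers the part of the bottom face on one side of that arc.

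It follows that the leaf through a line $y\in Y_0$ spreads over one side of $y$. It continues by peripheral discs as far as the frontier of $\Omega$, since it cannot contain a second line of $P$. The side is constant along $y$ and is invariant under translation. It is the same for all lines. Otherwise, after translating, we would have two nearby lines in the middle of $\Omega$ whose leaves spread toward each other, and these leaves would cross.

Say the leaves spread to the upper side. Over a face near the center of $\Omega$ we then find, in order, a peripheral disc for each line below that face and within distance $\rho_0/2$ of it. These discs are consecutive, since any disc between them belongs to a sheet trapped between their sheets, which must also reach $P$. By equivariance we can trim, using a fixed translation $g$ which moves downward by more than the diameter of a face plus $2c$.

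After trimming, the leaves still spread to the upper side. If we could repeat this forever, the original system would have a peripheral sheet over a half-plane, and its depth would be infinite.
\end{proof}

\begin{prop}\label{Dichotomy}
Let $r\in D(M)$ be parallel to no boundary edge. Then there is a realizable system of slope $r$ and depth at most $\rho_0$, or there is a closed realizable system of finite depth.
\end{prop}

\begin{proof}
Let $\F$ and $\Lambda$ be as in Section \ref{Moves}. By Lemma \ref{Untwist} we may assume that $\Lambda$ has infinite depth. Form $\bL$ as in Section \ref{Filling}. By compactness it has leaves consisting entirely of peripheral discs. These form a closed set, whose innermost leaf is a torus $T'$. Let $M'$ be the open component of $M-T'$ not containing $T$.

\medskip\noindent{\it Step 1. The system $\Lambda$ meets $M'$.}
Suppose not, and fix $\ell\in\mathcal L$. The discs labelled $\ell$ divide $\wt M$ into an upper and a lower part, which meet $\partial\wt M$ as the two sides of $\ell$ do. The connected invariant set $\wt M'$ lies in one part, say the lower. The same is then true for every translate of $\ell$. Fix a vertex $v$ of $P$. Every translate of $\ell$ having $v$ on its upper side must therefore meet a block of $e_v$.

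Such translates exist, since we can reach one by descending from $v$. So among the leaves of $\wt\F$ through the lower ends of the blocks of $e_v$, some have $v$ on their upper side. Choose one of these, $m$, which is minimal for the order given by ascending transversals. Descend from $m$ to a translate of $\ell$. This translate has $v$ on its upper side, so it meets a block of $e_v$. The lower end of that block contradicts the choice of $m$.

\medskip\noindent{\it Step 2. Suppose that $T'$ is isolated on the side of $M'$.}
Then $\Lambda\cap M'$ is a closed realizable system. Its closure has no leaf made of peripheral discs, so its depth is finite.

\medskip\noindent{\it Step 3. Suppose that leaves in $M'$ accumulate on $T'$.}
Near $T'$ their discs over each boundary face are peripheral and lie in one stack. Their labels are not eventually constant. Otherwise $\Z^2$ would fix a leaf of $\wt\F$, and $\F$ would have a torus leaf. Since the surviving part of a block is an interval, these labels are exactly the leaves of $\mathcal L$ in a half-open interval $J$ of the leaf space of $\wt\F$. Following sheets around $T'$ shows that the germ of $J$ at its open end is invariant under $\Z^2$, and is the same over every face.

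Let $Y$ be the line of leaves of $\wt\F$ which meet $P$. Their union is a connected open invariant set, and each component of its complement is bounded by a single leaf. If a terminal part of $J$ missed $Y$, its leaves would lie in one such component. That component and its boundary leaf would be invariant, which again gives a torus leaf. Now $J\cap Y$ is connected, because the leaf space is a simply connected 1-manifold. So a terminal part of $J$ lies in $Y$. As $\Z^2$ fixes no point of $Y$, the germ of $J$ is an end of $Y$.

The labels therefore index the discs near $T'$ by an end of $Y_0$. We can trim using any $g$ which translates far enough toward this end. The closure of the trimmed system has no leaf made of peripheral discs. So it has finite depth, and Lemma \ref{Untwist} applies.
\end{proof}

\section{Limits and Proof of Theorem 1.1}\label{Limits}

Assume that (a) fails, and let distinct slopes $r_i\in D(M)$ converge to $r$. Discard the finitely many which are parallel to boundary edges. By Lemma \ref{Closed} and Proposition \ref{Dichotomy}, there are realizable systems $\Lambda_i$ of slope $r_i$ and depth at most $\rho_0$. By Lemma \ref{Bound}, they have boundedly many stacks. We pass to a subsequence in which the stacks have the same types, order and co-orientations.

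\medskip\noindent{\it Step 1. The limit system.}
Fix a nonprincipal ultrafilter, and say ``for most $i$'' for membership in it. The ultraproducts of the sets of discs, with their orders and gluings, form a possibly uncountable normal system. The ends of its stacks, continued across faces, give countably many cuts on the edges. Choose countably many of its leaves so that any two of these cuts which are separated by a leaf are separated by a chosen leaf. Call the resulting normal system $\Lambda$. By construction it has the following property.
\begin{enumerate}
\item[$(*)$] Any finite set of discs of $\Lambda$, or of its thickening, and of complementary pieces of $\bL$ occurs also in $\bL_i$ for most $i$, with the same order along edges and the same incidences across faces.
\end{enumerate}
In particular, $\Lambda$ has depth at most $\rho_0$ and satisfies Definition \ref{Realizable}(2). It has slope $r$, since the constant $c$ is uniform. A simple closed curve made of $p$ arcs in a lifted leaf occurs in $\wt\Lambda_i$ for most $i$. There it bounds a disc made of at most $Cp$ normal discs, by Lemma \ref{Area}. So it bounds a disc in $\wt\Lambda$. Hence $\Lambda$ is realizable.

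Lemma \ref{Extend}, applied to the core $K_0$, gives a foliation $\F$ which contains $\bL$ and detects $r$. Let $\Phi$ be an admissible flow transverse to $\F$. Then $r\in Z(\Phi)$.

\medskip\noindent{\it Step 2. Nearby foliations.}
Let $\epsilon>0$. Enlarge $K_0$ to a core $K$ which contains all pieces between distinct stacks and all slabs of thickness at least $\epsilon$. Choose finitely many discs of the thickened system which, together with $K$, divide the rest of each cell into product regions of thickness less than $2\epsilon$. By $(*)$, for most $i$ we can place $\bL_i$ so that it contains these discs and has the pieces of $K$ among its complementary pieces. Its other discs lie in the thin product regions, and its other pieces are coherent slabs.

We claim that $K$ is a core for $\bL_i$ for most $i$. A small component formed by slabs outside $K$ has its frontier on $K$. By Lemma \ref{Area}, its size is bounded independently of $i$. If such a component existed for most $i$, one of finitely many patterns would occur for most $i$. That pattern would occur for $\bL$, contrary to the fact that $K$ is a core.

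By Lemma \ref{Extend}, the foliation $\F|_K$ extends to a foliation $\F_i$ containing $\bL_i$.

\medskip\noindent{\it Step 3. Transversality.}
In each thin region, the leaves of both $\F$ and $\F_i$ are parallel normal discs. View them as graphs over one such disc. Replace each graph of $\F_i$ by a convex combination of the graphs of $\F$ through its corners. As weights use a fixed partition of unity indexed by the corners, chosen compatibly across faces. This is an isotopy of $\F_i$, and it changes nothing in $K$.

The graphs being combined become uniformly $C^1$-close to one another as $\epsilon\to0$. So for small $\epsilon$, after smoothing along the faces, the tangent planes of $\F_i$ are as close as we like to those of $\F$. Thus $\F_i$ is transverse to $\Phi$. Its boundary foliation contains the boundary curves of $\Lambda_i$, so its slope is $r_i$. Hence $r_i\in Z(\Phi)$ for most $i$, which is (b). \qed

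\end{document}
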